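\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Schmidt's conjecture in dimensions four and higher]{Schmidt's conjecture on lattice points on curved hypersurfaces in dimensions four and higher, single distances in the lattice and uniform dimension growth}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
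Schmidt conjectured that the dilate by $R$ of a compact smooth hypersurface in $\R^d$, $d\ge3$, with non-vanishing Gaussian curvature contains $O(R^{d-2+\epsilon})$ lattice points. We prove this for all $d\ge4$, assuming only that three principal curvatures are non-zero. The sphere shows that the exponent is sharp. For positively curved surfaces in $\R^3$ we obtain the exponent $\frac87$, which is short of the conjectured exponent $1$.

As a consequence, in dimensions four and higher and for every smooth curved norm, a distance occurs $O(N^{2-\frac2d+\epsilon})$ times in a cubic grid of $N$ points. This should be compared with the $N^{2-\frac{2}{d+1}}$ incidences in the Valtr-type grid used by Iosevich and Senger to show that Falconer's estimate is sharp.

The main step is a bound for integer points on cubic threefolds that is uniform in the coefficients. A simpler form of the argument proves Heath-Brown's uniform dimension growth conjecture in every degree, including degree three.
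\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact subset of a $C^\infty$ hypersurface in $\R^d$, $d\ge 3$, and for $R\ge2$ let
$$ N_M(R)=\sup_{z\in\R^d}\#\big((RM+z)\cap\Z^d\big).$$
A conjecture of Schmidt (\cite{S85}, \cite{S86}; see also \cite{IT11}) says that if the Gaussian curvature does not vanish on $M$, then for every $\epsilon>0$
\begin{equation}\label{schmidt} N_M(R)\lesssim R^{d-2+\epsilon}. \end{equation}
We write $X\lesssim Y$ when $X\le CY$ with $C$ independent of $R$. The exponent cannot be lowered, since the $\approx R^d$ lattice points in a ball of radius $R$ about the origin lie on $O(R^2)$ concentric spheres.

Iosevich and Senger (\cite{IS10}) showed that Falconer's $\frac{d+1}{2}$ estimate is sharp for a norm built from paraboloids. They used a grid of $N$ points, compressed in one direction, in which one distance occurs $\approx N^{2-\frac2{d+1}}$ times. For the ordinary cubic grid, the same exponent appears as an upper bound. Indeed, the theorems of Hlawka (\cite{H50}) and Andrews (\cite{A63}) give
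$$N_{\partial B}(R)\lesssim R^{d-2+\frac2{d+1}}$$
for a smooth convex body $B$ with positive curvature. This cannot be improved for $C^2$ hypersurfaces (see \cite{CZ25}). Schmidt's conjecture predicts that for a fixed smooth body the cubic grid stays far from this extremal behavior.

Two approaches to (\ref{schmidt}) are available. The first is to bound the lattice point discrepancy of $B$. This settles the case of ellipsoids for $d\ge5$ (G\"otze \cite{Go04}). For general bodies, Guo (\cite{G12}), improving on M\"uller (\cite{M99}), obtained the exponent $\frac{231}{158}$ for $d=3$ and
$$d-2+\frac{d^2+3d+8}{d^3+d^2+5d+4}\quad\text{for } d\ge4.$$
The second approach is to cover the lattice points by a few algebraic hypersurfaces, following Bombieri and Pila (\cite{BP89}, \cite{P04}). One then needs a bound for integer points on these hypersurfaces that does not depend on their coefficients. The required bound is known in degrees four and higher, by work of Browning, Heath-Brown and Salberger (\cite{BHS06}), Salberger (\cite{Sa23}) and Vermeulen (\cite{V24}). For cubics the exponent in this line of work is $d-3+\frac2{\sqrt3}=d-2+0.154\ldots$, and cubics are what stands in the way of (\ref{schmidt}).

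In this paper we remove this obstacle when $d\ge4$.

\begin{theorem}\label{main}
Suppose that $d\ge4$ and that at least three principal curvatures are non-zero at every point of $M$. Then for every $\epsilon>0$,
$$N_M(R)\lesssim R^{d-2+\epsilon}.$$
If $d=3$ and the Gaussian curvature is positive on $M$, then $N_M(R)\lesssim R^{\frac87+\epsilon}$.
\end{theorem}

\begin{remark}
No convexity is assumed when $d\ge4$. The theorem concerns points lying exactly on $RM+z$ and gives no bound for the discrepancy. In three dimensions we have $\frac87<\frac2{\sqrt3}$, but we do not prove the conjecture.
\end{remark}

Cubics are also the exceptional case in the dimension growth problem. Heath-Brown (\cite{HB02}) conjectured the following statement. Salberger (\cite{Sa23}) completed its proof for $D\not=3$. For $D=3$ he obtained it with a constant depending on $X$, and obtained a uniform bound with exponent $n-1+\frac2{\sqrt3}+\epsilon$. To our knowledge the uniform statement for $D=3$ is new.

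\begin{theorem}\label{growth}
Let $X\subset\PP^N$ be an integral variety over $\Q$ of dimension $n$ and degree $D\ge2$. Then $X$ has at most $C(N,D,\epsilon)R^{n+\epsilon}$ rational points of height at most $R$.
\end{theorem}

Both proofs sort the points into residue classes, one prime of size $R^\eta$ at a time, and follow a lattice attached to each class. Such lattices appear in the work of Elkies (\cite{E00}) and Heath-Brown (\cite{HB02}), and chains of moduli in that of Salberger (\cite{Sa23}). The difficulty is that the lattice may become very skew. We choose the next prime separately for each point, so that the point is in general position modulo that prime with respect to the current lattice. This prevents the skewness from accumulating. The method is related to the height functions of Eskin, Margulis and Mozes (\cite{EMM98}) and to the filtrations of Faltings and W\"ustholz (\cite{FW94}). We also differentiate a family of polynomials vanishing at a moving point, a device familiar from Ein, K\"uchle and Lazarsfeld (\cite{EKL95}).

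\subsection{Structure of the paper}
In Section \ref{proof} we deduce Theorem \ref{main} from an algebraic statement, Theorem \ref{algebraic}. Section \ref{forms} contains two lemmas on lattices of polynomials, and Section \ref{moving} contains the geometric estimate that produces the exponents $2$ and $\frac87$. These are combined in Section \ref{counting} to prove Theorem \ref{algebraic}. Section \ref{distances} returns to the single distance problem, and Theorem \ref{growth} is proved in Section \ref{projective}. We end with some open problems.

\section{Proof of the main result}\label{proof}

\subsection{Algebraic underpinnings}
We may always assume that $R$ is large. A rational number, vector or polynomial has \emph{polynomial height} if its numerators and denominators are at most $R^{O(1)}$. We use the following standard facts.

\begin{itemize}
\item[(a)] A solvable linear system in a bounded number of unknowns, with coefficients of polynomial height, has a solution of polynomial height. For a homogeneous system, such solutions span the solution space. This is Cramer's rule.
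\item[(b)] A non-zero integer of polynomial height has $O_\eta(1)$ prime factors larger than $R^\eta$.
\item[(c)] An affine variety over $\Q$ of dimension at most $m$ and bounded degree has $O(R^m)$ integer points in a cube of side $R$. Its integer points lie in $O(p^m)$ residue classes modulo any prime $p$. The last statement also holds for rational points of projective varieties.
\end{itemize}

\begin{definition}
Let $n\in\{2,3\}$ and let $f$ be a real polynomial on $\R^{n+1}$. A point $x$ is a \emph{curved zero} of $f$ if $f(x)=0$, $\nabla f(x)\not=0$, and the Hessian $f''(x)$ is non-degenerate on $T_x=\nabla f(x)^\perp$. When $n=2$ we require it to be definite on $T_x$.
\end{definition}

Throughout the paper,
$$\gamma=\tfrac32\ \text{ if } n=3,\qquad \gamma=\tfrac74\ \text{ if } n=2.$$
Thus $n/\gamma$ equals $2$ and $\frac87$ respectively, and $n/\gamma\ge n-1$.

\begin{theorem}\label{algebraic}
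A polynomial $f\in\Z[x_1,\dots,x_{n+1}]$ of degree $D$ has at most $C(D,\epsilon)R^{n/\gamma+\epsilon}$ curved zeros in $\Z^{n+1}\cap[-R,R]^{n+1}$.
\end{theorem}

\subsection{Using the algebraic bound to count points on smooth hypersurfaces}
We now prove Theorem \ref{main}, assuming Theorem \ref{algebraic}. Cover $M$ by finitely many small graphs over coordinate hyperplanes. If $d\ge4$, the Hessian of each graphing function is non-degenerate on some rational three-dimensional subspace. After a unimodular change of variables, this subspace is spanned by the first three coordinate vectors. We fix the other $d-4$ integer variables of the base, in $O(R^{d-4})$ ways.

It is therefore enough to prove the bound $R^{n/\gamma+\epsilon}$ for the integer points $(y,\psi(y))\in\Z^{n+1}$, where $n\in\{2,3\}$ and
$$\psi(y)=R\,\phi\Big(\frac{y-z'}{R}\Big)+z''.$$
Here $\phi$ belongs to a bounded family of smooth functions on a cube, $|\det\phi''|\gtrsim1$, and $\phi''$ is definite if $n=2$. After an integer translation, $|z'|,|z''|\lesssim1$. Divide the range of $y$ into $O(R^{n\epsilon})$ cubes of side $R^{1-\epsilon}$ and fix one of them.

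\subsubsection{The auxiliary polynomial}
This step is the argument of \cite{BP89}. There are $m=\binom{D+n+1}{n+1}$ monomials of degree at most $D$ in $n+1$ variables. Evaluate them at $m$ of our points and take the determinant. On the graph, each monomial is $R^D$ times a function of $u=(y-z')/R$ with bounded derivatives, and $u$ varies in a cube of side $R^{-\epsilon}$. By Taylor expansion the determinant is $O(R^{Dm-\epsilon\sigma})$, where $\sigma\ge c_nm^{1+1/n}$ is the sum of the degrees of the $m$ lowest monomials in $n$ variables.

Since $m^{1/n}\ge c_n D^{1+1/n}$, we can choose $D=D(\epsilon)$ so that every such determinant is less than $1$ in absolute value, and hence zero. By (a), our points are zeros of a non-zero integer polynomial of degree at most $D$ and polynomial height.

At each point, some partial derivative of this polynomial, possibly of order zero, vanishes and has non-zero gradient. There are $O(1)$ such derivatives. So it suffices to count those of our points at which $f=0$ and $\nabla f\not=0$, for one integer polynomial $f$ of degree at most $D$ and polynomial height. Theorem \ref{algebraic} counts the curved zeros.

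\subsubsection{Zeros that are not curved}
Put $g(y)=f(y,\psi(y))$. There is a constant $C$, independent of $\alpha$, such that
\begin{equation}\label{derivs} |\partial^\alpha g|\lesssim_\alpha R^{C-|\alpha|}. \end{equation}
We also choose $C$ so that $|f''|\le R^C$ on the graph.

Suppose that $|\nabla g|$ and $|g''|$ are at most $R^{-C-2}$ at one of our points. Write $f_{n+1}$ for the derivative of $f$ in the last variable. We have $\nabla g=\nabla_yf+f_{n+1}\nabla\psi$ and $|\nabla f|\ge1$, so $|f_{n+1}|\gtrsim1$. Thus $\{f=0\}$ is locally the graph of a function $\tilde\psi$. Implicit differentiation shows that, at the point,
$$\nabla\tilde\psi=\nabla\psi+O(R^{-C-2}),\qquad \tilde\psi''=\psi''+O(R^{-2}).$$
Since $\psi''=R^{-1}\phi''$, the point is a curved zero.

Consequently, at a zero that is not curved, $|\partial_e g|+|\partial_e^2g|\gtrsim R^{-C-2}$ for some $e$ of the form $e_i$ or $e_i+e_l$. Suppose that a line in the direction $e$ contains $k\ge3$ zeros of $g$ in our cube. By Rolle's theorem and (\ref{derivs}),
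$$|\partial_eg|+|\partial_e^2g|\lesssim_k R^{C-\epsilon(k-2)}$$
on the whole of its intersection with the cube. For $k$ large in terms of $C$ and $\epsilon$, this is incompatible with the lower bound. The integer points of the cube lie on $O(R^{n-1})$ lines in each of these directions, so $O(R^{n-1})$ zeros are not curved.

Summing over the cubes gives $O(R^{n/\gamma+(n+1)\epsilon})$ points. This proves Theorem \ref{main}. \qed

\section{Leading forms of integer-valued polynomials}\label{forms}

Let $H_j$ be the space of real forms of degree $j$ in $n+1$ variables, with the Euclidean norm of the coefficients. For $S\subset\Z^{n+1}$, let $\Lambda_j(S)\subset H_j$ consist of the degree $j$ parts of the rational polynomials of degree at most $j$ that take integer values on $S$. This is an additive group containing all integer forms. It grows when $S$ shrinks, and $\Lambda_j(S)\Lambda_l(S)\subset\Lambda_{j+l}(S)$.

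\begin{lemma}\label{few}
Let $S\subset\Z^{n+1}\cap[-R,R]^{n+1}$ and $j\ge1$. If $H_j$ is spanned by elements of $\Lambda_j(S)$ of norm at most $R^{-j-1}$, then $\#S\lesssim_j1$.
\end{lemma}

\begin{proof}
Put $J=j(j+2)$. If $m\ge J$, write $m=aj+b$ with $a\ge j+2$ and $0\le b<j$. Multiply $a$ of the given forms by a monomial of degree $b$. The products lie in $\Lambda_m(S)$, span $H_m$, and are $O_m(R^{b-a})=O_m(R^{-3})$ on the cube.

Suppose that $S$ contains $k$ distinct points $y_1,\dots,y_k$, where $k\ge J$ is a large constant depending on $j$. By the pigeonhole principle there is a non-zero $c\in\Z^k$, with $|c_i|\le R$, such that the functional $L(g)=\sum c_ig(y_i)$ vanishes on polynomials of degree less than $J$.

Assume that $L$ vanishes in degrees less than $m$, where $J\le m\le k$. Let $h$ be one of the products above, and let $g$ be an integer-valued polynomial with leading part $h$. Then $L(h)=L(g)$ is an integer of size $O(R^{-2})$, so it is zero. By induction, $L$ vanishes on all polynomials of degree at most $k$. These polynomials take arbitrary values at $y_1,\dots,y_k$, so $c=0$, a contradiction.
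\end{proof}

We will shrink a basis of forms until Lemma \ref{few} applies. Progress is measured as follows. Let $E$ be a Euclidean space of dimension $r$, and put
\begin{equation}\label{eta} K=1+\log r,\qquad \eta=\frac1{4Kj^2}. \end{equation}
The \emph{level} of a basis $b=(b_1,\dots,b_r)$ of $E$ is
$$\ell(b)=\frac1K\log\sum_{i=1}^r|b_i|^{K/\log R}.$$
Note that $|b_i|\le R^{\ell(b)}$ for all $i$, and that $\ell(b)\le1$ if all $|b_i|\le1$.

\begin{lemma}\label{step}
Let $|b_1|\le\dots\le|b_r|$ and $p\ge R^\eta$. Suppose that $0\le w_i\le2j$ and
\begin{equation}\label{tails} w_{i+1}+\dots+w_r\ge\omega(r-i)\qquad(0\le i<r). \end{equation}
Let $v_i\in p^{-w_i}b_i+\operatorname{span}(b_1,\dots,b_{i-1})$. If $R$ is large in terms of $r$ and $j$, the lattice generated by $v_1,\dots,v_r$ contains a basis $b'$ of the vector space $E$ with
$$\ell(b')\le\ell(b)-\eta(\omega-1).$$
\end{lemma}

\begin{proof}
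The Gram--Schmidt lengths $\beta_i$ of $v_1,\dots,v_r$ satisfy $\beta_i\le p^{-w_i}|b_i|$. Let $b'_1,\dots,b'_r$ be independent lattice vectors attaining the successive minima $\lambda_1\le\dots\le\lambda_r$.

Put a sublattice of rank $k$ in echelon form with respect to the $v_i$. This shows that its covolume is at least the product of the $k$ smallest $\beta_i$. Hence $\lambda_1\cdots\lambda_k$ is at least that product. By Minkowski's second theorem, $\lambda_1\cdots\lambda_r\le C_r\beta_1\cdots\beta_r$. So, for every $k$, the product of the $k$ largest $\lambda_i$ is at most $C_r$ times the product of the $k$ largest $\beta_i$. In other words, the numbers $\log(\lambda_i/C_r)$ are weakly majorized by the numbers $\log\beta_i$. With $\theta=K/\log R$, convexity gives
$$\sum\lambda_i^\theta\le C_r^\theta\sum\beta_i^\theta\le C_r^\theta\sum|b_i|^\theta e^{-K\eta w_i}\le C_r^\theta\sum|b_i|^\theta\big(1-K\eta w_i+2K^2\eta^2j^2\big).$$
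The numbers $|b_i|^\theta$ are non-decreasing, so (\ref{tails}) and summation by parts give $\sum|b_i|^\theta w_i\ge\omega\sum|b_i|^\theta$. Therefore
$$\ell(b')\le\ell(b)-\eta\omega+\frac\eta2+\frac{\log C_r}{\log R},$$
and the lemma follows.
\end{proof}

\section{Vanishing at a moving point}\label{moving}

The purpose of this section is to verify (\ref{tails}) for the weights that arise from a hypersurface. Let $f\in\Z[x_1,\dots,x_{n+1}]$ be irreducible over $\C$, of degree $D\ge3$, and suppose that it has a curved zero. Let $X=\{f=0\}\subset\C^{n+1}$ and let $F$ be the degree $D$ part of $f$. For $x\in X$ write
\begin{equation}\label{taylor} f(x+v)=P_x(v)+Q_x(v)+(\text{terms of degree at least } 3), \end{equation}
where $P_x$ is linear and $Q_x$ is quadratic. Near a curved zero, $Q_x$ is non-degenerate on $T_x=\ker P_x$, and the Gauss map $x\mapsto T_x$ is locally biholomorphic.

\begin{lemma}\label{regular}
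On some non-empty open subset of $X$, in the usual topology, $Q_x$ is non-degenerate on $T_x$ and $P_x,Q_x,F$ is a regular sequence.
\end{lemma}

\begin{proof}
Regularity means that the common zero set of the three forms in $\PP^n$ is finite if $n=3$ and empty if $n=2$. This is an open condition. Suppose that it fails throughout a neighborhood of a curved zero. We show that $X$ is a quadric, which contradicts $D\ge3$.

Let $n=3$. Then the smooth conic $\{P_x=Q_x=0\}$ lies on the surface $\{F=0\}$. By Bertini's theorem, a general plane meets each component of that surface in an irreducible curve of the same degree. So there is a fixed quadratic form $Q_0$ whose restriction to $T_x$ is a non-zero multiple of that of $Q_x$, for all $x$ in an open set. In particular $Q_0$ has rank $3$ or $4$.

If the rank is $4$, let $\nu$ be the unit normal to $X$ for the complex metric $Q_0$. Then $d\nu=\kappa\,dx$ with $\kappa\not=0$. Hence $d\kappa\wedge dx=0$, so $\kappa$ and $x-\nu/\kappa$ are constant, and $X$ is a quadric. If the rank is $3$, the kernel of $Q_0$ is transverse to $T_x$. Taking it as the last axis, $X$ is locally the graph of a function $u$ with $u''=\kappa Q_0$. The symmetry of the third derivatives of $u$ forces $\kappa$ to be constant, and again $X$ is a quadric.

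Let $n=2$. The equations $P_x=Q_x=0$ define two holomorphic direction fields. At real points they are complex conjugate, so $F$ vanishes on both. By analytic continuation the same holds at nearby complex points. Let $v$ be a vector field in one of these directions and let $v'$ be its derivative along itself. Differentiating $P_x(v)=0$ gives $P_x(v')=-2Q_x(v)=0$. Also, $v'$ is tangent to the reduced cone $\{F=0\}$ at $v$. For general $x$ the plane $T_x$ meets this cone transversally along $v$, so $v'$ is parallel to $v$. Thus the integral curves of both fields are lines. So $X$ is doubly ruled and is a quadric.
\end{proof}

Let $A=\C[v_1,\dots,v_{n+1}]/(F)$, with graded pieces $A_j$. Fix $j$, and let $E_x^k\subset A_j$ be the degree $j$ part of the ideal $(P_x,Q_x)^k$.

\begin{proposition}\label{weights}
Let $W\subset A_j$ be a subspace defined over $\Q$. There is a rational polynomial $G$ of degree $O_{D,j}(1)$, not divisible by $f$, such that for all $x\in X$ with $G(x)\not=0$,
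\begin{equation}\label{mean} \sum_{k\ge1}\dim\frac{E^k_x+W}{W}\ge\big((\gamma-1)j-D\big)\dim\frac{A_j}{W}. \end{equation}
\end{proposition}

\begin{proof}
Each $\dim(E_x^k+W)$ is the rank of a matrix whose entries are rational polynomials in $x$ of bounded degree. Let $G$ be a product of minors, not vanishing identically on $X$, such that all these ranks take their maximal values on $X$ wherever $G\not=0$. It is then enough to prove (\ref{mean}) at one point of $X$. We work in the open set of Lemma \ref{regular} and drop the subscript $x$.

\emph{The case $n=3$.} The ring $B=A/(P,Q)$ is a complete intersection of dimension one, with Hilbert series $(1+t)(1+t+\dots+t^{D-1})/(1-t)$. Thus $\dim B_c=2D$ for $c\ge D$, and some linear form is not a zero divisor in $B$.

Order the pairs $(a,b)$ of non-negative integers first by $a+b$ and then by $a$. Let $E^{a,b}\subset A_j$ be spanned by the multiples of $P^{a'}Q^{b'}$ with $(a',b')$ equal to or later than $(a,b)$. This filtration refines the filtration $E^k$. Since $P,Q$ is a regular sequence in $A$, its successive quotients are $P^aQ^bB_{j-a-2b}$. Let $W_{a,b}\subset B_{j-a-2b}$ be the image of $W\cap E^{a,b}$. Shrink the open set so that all these spaces have constant dimension.

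We claim that
\begin{equation}\label{monotone} B_1\cdot W_{a,b}\subset W_{a-1,b}\qquad(a\ge1). \end{equation}
Since the ranks are constant, an element of $W\cap E^{a,b}$ extends to a local holomorphic family
$$g_x=P_x^aQ_x^b\,h_x+\sum_{(a',b')\text{ later}}P_x^{a'}Q_x^{b'}h_x^{a',b'}\ \in W,$$
with holomorphic coefficients. Differentiate in $x$ along a vector $\xi\in T_x$. The derivative lies in $W$, because $W$ does not depend on $x$. One of its terms is
$$a\,P^{a-1}Q^b\,(\partial_\xi P)\,h.$$
Every other term is a multiple of some $P^{a'}Q^{b'}$ with either $a'+b'\ge a+b$, or $a'+b'=a+b-1$ and $a'\ge a$. These pairs are all later than $(a-1,b)$. Hence $(\partial_\xi P)h\in W_{a-1,b}$. Now $\partial_\xi P=f''(x)[\xi,\cdot\,]$, and $f''(x)$ is non-degenerate on $T_x$. So these forms give all linear forms modulo $P$, which proves (\ref{monotone}).

It follows that $\dim W_{a,b}$ is non-increasing in $a$. Put
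$$n_{a,b}=\dim B_{j-a-2b}-\dim W_{a,b}.$$
For fixed $b$, the numbers $n_{a,b}$ are non-decreasing in the range $0\le a\le j-2b-D$. Every $a\ge0$ outside this range exceeds $\frac12(j-2b-D)$. Therefore
$$\sum_a a\,n_{a,b}\ge\frac{j-2b-D}{2}\sum_an_{a,b}.$$
Adding $b\sum_an_{a,b}$ to both sides and summing over $b$, we obtain
$$\sum_{a,b}(a+b)\,n_{a,b}\ge\frac{j-D}2\sum_{a,b}n_{a,b}.$$
The left side is the left side of (\ref{mean}), and $\sum n_{a,b}=\dim A_j/W$. This proves (\ref{mean}) with $\gamma=\frac32$.

\emph{The case $n=2$.} Apply the same argument to the filtration of $A_j$ by the powers of $P$ alone. The ring $B=A/(P)$ is a complete intersection of dimension one, and $\dim B_c=D$ for $c\ge D$. We find that $A_j/W$ has a basis represented by elements of the spaces $P^aA_{j-a}$, in which the average value of $a$ is at least $\frac12(j-D)$.

The ring $A/(P,Q)$ vanishes in degrees greater than $D$. So $A_c=PA_{c-1}+QA_{c-2}$ for $c>D$. Iterating, $A_c\subset(P,Q)^k$ for some $k\ge\frac12(c-D)$. Hence $P^aA_{j-a}\subset E^k$ for some $k\ge\frac12(j+a-D)$. The average of these values of $k$ over the basis is at least $\frac34(j-D)$. This proves (\ref{mean}) with $\gamma=\frac74$.
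\end{proof}

\section{Counting curved zeros}\label{counting}

We now prove Theorem \ref{algebraic}. Let $S_0$ be the set to be counted, and assume that it is not empty.

\subsection{Reductions}
A curved integer zero lies on exactly one irreducible factor of $f$ over $\C$. That factor is Galois invariant up to a scalar, so it is defined over $\Q$, and the point is a curved zero of it. We may therefore assume that $f$ is irreducible over $\C$, has coprime integer coefficients, and has degree $D\ge2$.

If some rational polynomial of degree at most $D$ vanishes on $S_0$ and is not a multiple of $f$, then $\#S_0\lesssim R^{n-1}$ by (c). Otherwise $f$ has polynomial height by (a), and we assume this from now on.

Suppose that $D=2$. The quadratic part of $f$ has rank at least two, so it is non-degenerate on a plane spanned by bounded integer vectors. After a bounded unimodular change of variables, write $x=(y,w)\in\Z^2\times\Z^{n-1}$ and complete the square in $y$. The equation becomes
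$$aU^2+bV^2=N(w),$$
where $ab\not=0$, the integer affine forms $U,V$ are independent in $y$, and all the data have polynomial height. The polynomial $N$ is not zero, because $f$ is irreducible over $\C$. If $N(w)\not=0$, the classical divisor bound for binary quadratic equations (\cite{VW95}, Lemma 3.5) gives $O(R^\epsilon)$ solutions $y$. The $O(R^{n-2})$ zeros of $N$ contribute $O(R)$ solutions each. Thus $\#S_0\lesssim R^{n-1+\epsilon}$, and we may assume that $D\ge3$.

\subsection{One step of the iteration}
Fix a large integer $j$ and put $\omega=\gamma j-D$. Let $E$ be the orthogonal complement of $FH_{j-D}$ in $H_j$, and let $\pi$ be the orthogonal projection onto $E$. We use $\pi$ to identify $E$ with the real part of $A_j$. Let $r=\dim E$ and define $\eta$ by (\ref{eta}).

If $S\subset S_0$, then $f$ vanishes on $S$, so $\Lambda_j(S)$ contains every rational form in $FH_{j-D}$. In particular, $\pi$ maps $\Lambda_j(S)$ into itself. Moreover, Lemma \ref{few} applies to $S$ as soon as $E$ has a basis in $\Lambda_j(S)$ with norms at most $R^{-j-1}$.

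We say that $S\subset S_0$ is a \emph{cell of level $\ell$} if $\Lambda_j(S)$ contains a basis $b$ of $E$, of polynomial height, with $\ell(b)\le\ell$. The projections of the monomials show that $S_0$ is a cell of level $1$.

\begin{lemma}\label{split}
A cell of level $\ell\le1$ is the union of $O(R^{n\eta})$ cells of level $\ell-\eta(\omega-1)$ and an exceptional set. The exceptional set lies on a variety over $\Q$ of dimension at most $n-1$ and degree $O_{D,j}(1)$.
\end{lemma}

\begin{proof}
Let $S$ be the cell. Order its basis by increasing length, and put $W_i=\operatorname{span}(b_1,\dots,b_i)$. Apply Proposition \ref{weights} to $W_0,\dots,W_{r-1}$. The exceptional set consists of the points of $S$ at which one of the resulting polynomials $G$ vanishes.

Let $x$ be any other point of $S$. Let $k_i\le j$ be the largest $k$ for which $E_x^k$ meets $b_i+W_{i-1}$, and put $w_i=j+k_i$. The left side of (\ref{mean}) for $W=W_i$ equals $k_{i+1}+\dots+k_r$. So the $w_i$ satisfy (\ref{tails}).

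The space $E_x^{k_i}$ is spanned by the projections of the integer forms
\begin{equation}\label{generators} P_x^aQ_x^bv^\alpha,\qquad a+b=k_i,\quad a+2b+|\alpha|=j. \end{equation}
By (a), there are $u_i\in b_i+W_{i-1}$ and a positive integer $m$, all of polynomial height, such that each $mu_i$ is an integer combination of these projections. Call a prime $p$ \emph{suitable for $x$} if $p\nmid m$. By (b), there is a list of $O(1)$ primes in $[R^\eta,2R^\eta]$ that contains a suitable prime for every $x$.

Assign such a prime to each $x$, and group the points by the prime $p$ and by their residue class modulo $p$. By (c) there are $O(R^{n\eta})$ groups. Let $S'$ be one of them and fix $x\in S'$. For $y\in S'$ we have $y\equiv x \pmod p$ and $f(y)=0$. By (\ref{taylor}), the polynomials
$$\frac{y_l-x_l}{p},\qquad\frac{P_x(y-x)}{p^2},\qquad\frac{P_x(y-x)+Q_x(y-x)}{p^3}$$
take integer values on $S'$. Taking products, we see that $p^{-w_i}$ times any form in (\ref{generators}) lies in $\Lambda_j(S')$. Hence $p^{-w_i}mu_i\in\Lambda_j(S')$.

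We also have $b_i\in\Lambda_j(S')$. Choose $1\le m'\le p^{w_i}$ with $mm'\equiv1\pmod{p^{w_i}}$. Then
$$v_i=m'\,p^{-w_i}mu_i-\frac{mm'-1}{p^{w_i}}\,b_i$$
lies in $\Lambda_j(S')$ and in $p^{-w_i}b_i+W_{i-1}$. Lemma \ref{step} gives a basis $b'$ in $\Lambda_j(S')$ of level at most $\ell-\eta(\omega-1)$. Its vectors have norm at most $R$ and lie in the lattice generated by the $v_i$, so they have polynomial height.
\end{proof}

\subsection{Completing the count}
Apply Lemma \ref{split} repeatedly, starting from $S_0$. After $s$ steps, put $t=s\eta$. There are $O(R^{nt})$ cells, of level
$$\ell_t=1-t(\omega-1).$$
We stop as soon as $\ell_t\le-j-1$. This happens at a time $t\le\frac1\gamma+O_D(\frac1j)$. The number of steps does not depend on $R$, so all heights remain polynomial. By Lemma \ref{few}, each final cell has $O(1)$ points. The final cells thus contribute $O(R^{n/\gamma+O_D(1/j)})$ points.

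Next consider the exceptional set of a cell at an earlier time $t$, with basis $b$. Put
$$\tau=\frac{\ell_t+j+1}{j}=1-\gamma t+O_D\Big(\frac1j\Big),$$
so that $\tau>0$. Choose a prime $p\in[R^{\tau+\eta},2R^{\tau+\eta}]$ that does not divide the denominators of $b$. By (c), the exceptional set meets $O(p^{n-1})$ residue classes modulo $p$.

Let $S'$ be its intersection with one class. Then $\Lambda_j(S')$ contains each $b_i$, and it contains $p^{-j}$ times every integer form. Since the denominator of $b_i$ is prime to $p$, it contains $p^{-j}b_i$. These vectors have norm at most $R^{\ell_t-j\tau}=R^{-j-1}$, so $\#S'\lesssim1$ by Lemma \ref{few}.

The exceptional sets at time $t$ therefore contain $O(R^\kappa)$ points in all, where
$$\kappa=nt+(n-1)(1-\gamma t)+O_D\Big(\frac1j\Big)\le\frac n\gamma+O_D\Big(\frac1j\Big).$$
In the last inequality we used $n\ge(n-1)\gamma$ and $t\le\frac1\gamma+O_D(\frac1j)$. Taking $j$ large in terms of $D$ and $\epsilon$ completes the proof of Theorem \ref{algebraic}. \qed

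\section{Connections with the single distance problem}\label{distances}

Let $B\subset\R^d$ be a symmetric convex body with a smooth boundary of positive Gaussian curvature, and let $\|\cdot\|_B$ be its norm. Let $P=q^{-1}\Z^d\cap[0,1)^d$, a set of $N=q^d$ points.

\begin{corollary}\label{single}
If $d\ge4$, then uniformly in $t>0$,
$$\#\{(x,y)\in P\times P:\|x-y\|_B=t\}\lesssim N^{2-\frac2d+\epsilon}.$$
Moreover, every $x\in\R^d$ with $|x|\lesssim1$ has $\gtrsim N^{\frac2d-\epsilon}$ distinct $B$-distances to the points of $P$.
\end{corollary}

\begin{proof}
Only $t\lesssim1$ can occur. For fixed $x$, the points $qy$ with $\|x-y\|_B=t$ are lattice points on a translate of $qt\,\partial B$. By Theorem \ref{main} there are $O(q^{d-2+\epsilon})$ of them. Both assertions follow.
\end{proof}

The Euclidean norm shows that both exponents are sharp. Thus, in dimensions four and higher, no smooth curved norm has more single distances in the cubic grid than the Euclidean norm does, up to a factor $N^\epsilon$. In particular, the compression of the grid in \cite{IS10} is essential for reaching $N^{2-\frac2{d+1}}$.

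\section{An analog in projective space}\label{projective}

In this section we prove Theorem \ref{growth}. Here linear forms suffice, and it is simpler to work with the lattice containing the points.

Represent the rational points by a set $S$ of primitive integer vectors of length $O(R)$. By (c), a subvariety of dimension at most $n-1$ and bounded degree contributes $O(R^n)$ points. So we may discard the singular points and assume that $X$ is irreducible over $\C$. The ideal of $X$ is generated in degrees bounded in terms of $N$ and $D$. We may assume that every form of such a degree that vanishes on $S$ also vanishes on $X$. By (a), the ideal then has integer generators $G_1,\dots,G_k$ of polynomial height.

Let $U$ be the linear span of $S$, which is also the span of the cone over $X$. Put $r=\dim U$ and $\Gamma_0=U\cap\Z^{N+1}$. Since $D\ge2$, we have
$$r\ge n+2.$$
At each $x\in S$, the linear forms $\nabla G_l(x)$ have rank $r-1-n$ on $U$.

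Fix a small $\eta>0$. We claim that for each integer $s\ge0$ with $(s-2)\eta\le1$, all but $O(R^{n+n\eta})$ points of $S$ are covered by $O(R^{ns\eta})$ lattices $\Gamma\subset\Gamma_0$, of index $R^{O(1)}$, satisfying
\begin{equation}\label{balanced} \operatorname{covol}\Gamma\ge R^{rs\eta},\qquad\lambda_1(\Gamma)\gtrsim R^{(s-1)\eta}. \end{equation}
For $s=0$ we take $\Gamma_0$. Suppose that the claim holds for some $s$ with $(s-1)\eta\le1$, and let $\Gamma$ be one of the lattices.

Let $U'\subset U$ be the hyperplane spanned by vectors attaining the first $r-1$ successive minima of $\Gamma$. The cone over $X$ meets $U'$ in dimension at most $n$. Using coordinates in a reduced basis of $\Gamma$, (c) shows that $U'$ contains $O(R^{n-n(s-1)\eta})$ points of $S\cap\Gamma$. Summed over all $\Gamma$, this is $O(R^{n+n\eta})$. We discard these points.

For each remaining $x\in S\cap\Gamma$, call a prime $p$ suitable if the following hold:
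\begin{itemize}
\item $p$ does not divide $[\Gamma_0:\Gamma]$;
\item $p$ does not divide the image of $x$ in $\Gamma/(\Gamma\cap U')\cong\Z$;
\item the forms $\nabla G_l(x)$ have rank $r-1-n$ on $\Gamma_0/p\Gamma_0$.
\end{itemize}
The unsuitable primes divide a non-zero integer of polynomial height. By (b), a list of $O(1)$ primes in $[R^\eta,2R^\eta]$ contains a suitable prime for every $x$. Group the points by such a prime and by their reduction in $\PP^N(\mathbb F_p)$. By (c) there are $O(R^{n\eta})$ groups.

Fix a point $x$ in a group. Any point $y$ of that group has the form $y=cx+pv$ with $v\in\Gamma$ and $p\nmid c$. Expanding $G_l(y)=0$ modulo $p^2$ gives $\nabla G_l(x)\cdot v\equiv0\pmod p$. So the group lies in the lattice
$$\Gamma'=\Z x+p\,\{v\in\Gamma:\nabla G_l(x)\cdot v\equiv0\ (\mathrm{mod}\ p)\text{ for all } l\}.$$
By Euler's identity $\nabla G_l(x)\cdot x=0$, so the index of $\Gamma'$ in $\Gamma$ is $p^{r-1}p^{r-1-n}\ge p^r$. This gives the first inequality in (\ref{balanced}) for $s+1$.

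For the second, take a non-zero $y=cx+pv\in\Gamma'$. If $y\in U'$, then $p\mid c$ by the choice of $p$. Hence $y\in p\Gamma$ and $|y|\ge p\lambda_1(\Gamma)\gtrsim R^{s\eta}$. If $y\notin U'$, then
$$|y|\ge\lambda_r(\Gamma)\gtrsim(\operatorname{covol}\Gamma)^{1/r}\ge R^{s\eta}.$$
This proves the claim for $s+1$.

Finally, take the first $s$ with $(s-1)\eta>1$. By (\ref{balanced}), the lattices then contain no point of $S$. Hence $\#S\lesssim R^{n+n\eta}$, and Theorem \ref{growth} follows. \qed

\section{Concluding remarks}

Schmidt's conjecture is now open only for $d=3$. For positively curved surfaces, the argument of Section \ref{proof} and the results of \cite{V24} leave only cubic surfaces to be understood. Our argument stops at $\frac87$ for a definite reason. For a cubic surface the weights in Lemma \ref{split} have average $(\frac74+o(1))j$, whereas the conjecture would require $2j$.

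\begin{problem}
Does a cubic polynomial in three variables have $O(R^{1+\epsilon})$ curved integer zeros in $[-R,R]^3$, uniformly in its coefficients?
\end{problem}

Falconer's estimate, and the incidence counts in \cite{IS10}, concern thin shells. We have used in an essential way that the points satisfy an exact equation.

\begin{problem}
Let $d=4$ or $d=5$, and let $B$ be a smooth convex body with positive curvature. Are there $O(R^{d-2+\epsilon})$ lattice points within distance $R^{-1}$ of $R\,\partial B$?
\end{problem}

\end{document}
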